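\documentclass[11pt,oneside]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}
\newcommand\bA{\mathbb{A}}
\newcommand\bB{\mathbb{B}}
\newcommand\bC{\mathbb{C}}
\newcommand\bK{\mathbb{K}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\bR{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\bY{\mathbb{Y}}
\newcommand\bW{\mathbf{W}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fu{\mathfrak{u}}
\newcommand\la{\lambda}
\newcommand\inv{^{-1}}
\newcommand\git{/\!\!/}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Sk{\operatorname{Sk}}
\newcommand\ord{\operatorname{ord}}
\newcommand\dv{\operatorname{div}}
\newcommand\Hom{\operatorname{Hom}}

\title{Wolpert's formula for the volume form of a character variety,\\ and the sphere at infinity}
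\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a connected component of the character variety, possibly twisted, of a closed oriented surface of genus at least two, for any connected complex reductive group. From a pants decomposition we construct an explicit torus whose function field is a finite Galois extension of that of $X$. We show that the symplectic volume form of $X$ pulls back to the invariant form of this torus. We deduce that $X$ has a log Calabi--Yau compactification, and that the dual complex of its boundary is homeomorphic to a sphere. This proves the homotopy sphere part of the geometric P$=$W conjecture for closed surfaces in every rank.
\end{abstract}

\begin{center}
{\bf Introduction}
\end{center}

Let $\Sigma_g$ be a closed oriented surface of genus $g\ge2$, with a pants decomposition $\{\delta_i\}_{i=1}^{3g-3}$. Wolpert's formula \cite{W}
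\begin{equation}\label{eq:W}
\omega_{\mathrm{WP}}=\sum_{i=1}^{3g-3}d\tau_i\wedge dl_i
\end{equation}
says that lengths and twists are Darboux coordinates on Teichm\"uller space. Kawazumi \cite{Kaw} obtains it by evaluating Goldman's cup product \cite{G1} on an explicit cocycle, on a cell decomposition with squares along the $\delta_i$ and hexagons inside the pants. For $PSL_2(\bR)$ only the squares contribute, and he points to the hexagons as the obstacle in higher rank. On the Hitchin component of $PSL_n(\bR)$, Darboux coordinates are known by other methods \cite{SWZ,SZ}.

In the exponentiated coordinates, \eqref{eq:W} is a form with logarithmic poles. So it also carries information about the complex character variety at infinity. In this paper we compute the contribution of the pants to the top exterior power of the symplectic form, for every reductive group, and use it to determine the boundary of the character variety.

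Let $G\neq1$ be a connected complex reductive group, and $\zeta$ a central element of its derived group. Throughout, $X$ is a connected component of
$$
\Bigl\{(a_1,b_1,\dots,a_g,b_g)\in G^{2g};\ \prod_{i=1}^g[a_i,b_i]=\zeta\Bigr\}\git G,
$$
and $N=\dim X$. It is a normal affine variety. It is smooth when $G=SL_n$ or $GL_n$ and $\zeta$ is a primitive $n$-th root of unity. We write $\Omega$ for its symplectic volume form.

Two conjectures describe $X$ at infinity. The first is folklore and says that $X$ is log Calabi--Yau; see \cite{Si,Wh,MMS}. The second belongs to the geometric P$=$W conjecture of Katzarkov, Noll, Pandit and Simpson \cite{KNPS,Si}. It says that the dual complex of the boundary has the homotopy type of $S^{N-1}$. We prove both. In the statement, ``dlt'' means divisorial log terminal.

\begin{main}
{\rm (1)} There is a normal projective variety $\overline X\supset X$ whose boundary $D=\overline X\setminus X$ is the support of an ample divisor, such that $(\overline X,D)$ is log canonical and $\dv\Omega=-D$. In particular $K_{\overline X}+D\sim0$. There is also a $\bQ$-factorial projective dlt pair $(M,D_M)$ with $\dv\Omega=-D_M$, such that $M\setminus D_M$ is projective and birational over $X$. If $X$ is smooth, then $M\setminus D_M=X$.

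{\rm (2)} The dual complex of $D_M$ is homeomorphic to $S^{N-1}$.

{\rm (3)} If $X$ is smooth, the dual complex of the boundary of every simple normal crossing compactification of $X$ is homotopy equivalent to $S^{N-1}$.
\end{main}

The geometric P$=$W conjecture predicts moreover that the natural map from a neighborhood of infinity to this sphere is homotopic to the one given by the Hitchin fibration. We do not prove that assertion.

The closest earlier results are the following. Simpson \cite{Si} obtained the homotopy sphere for $SL_2$ on punctured spheres, using Fenchel--Nielsen coordinates. Whang \cite{Wh} proved the log Calabi--Yau property for $SL_2$ on surfaces with boundary. Closed surfaces are treated for $SL_2$ in \cite{AFF,AB}. Mauri, Mazzon and Stevenson \cite{MMS} settled the cases of genus one and of rank one. We borrow from them the idea of computing the dual complex as the skeleton of a finite quotient of a torus. Su \cite{Su}, building on Mellit's cell decomposition, obtained the homotopy sphere for $GL_n$ when some puncture has regular semisimple monodromy, a hypothesis which excludes closed surfaces. As far as we know, both conjectures were open for closed surfaces of genus $g\ge2$ and simple groups of rank at least two.

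Our coordinates on a pair of pants are those of Fock and Goncharov \cite{FG}, written with Lusztig's factorization \cite{Lus}. Combining them with lengths and twists is a familiar idea \cite{SWZ,HK}. The Weyl group action on them is studied by Goncharov and Shen \cite{GS}, and our formula for it is a case of the geometric crystal action of Berenstein and Kazhdan \cite{BK}. We prove all the formulas we need.

The argument rests on two observations. First, each pair of pants contributes three Weyl denominators to $\Omega$, and the squares cancel them exactly. Second, on the valuations at infinity the Weyl group of $\delta_i$ moves, in suitable coordinates, only the length and the twist of $\delta_i$. These form the complexification of a Cartan subspace, whose quotient by the Weyl group is a vector space by Chevalley's theorem.

In \S1 we put a framed cocycle on a pair of pants into a standard form. In \S2 we glue the pants. In \S3 we compute the first variation of the cocycle and prove the analogue of \eqref{eq:W} for $\Omega$. In \S4 we determine the skeleton, and in \S5 we construct the compactification and finish the proof. The appendix, \S6, collects the facts we use on the singularities of $X$.

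\medskip
\noindent{\bf Notation and the volume form}: Unless stated otherwise, in \S\S1--3 the group $G$ is semisimple and simply connected, with center $Z$ and rank $r$. We fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$. The Weyl group is $W$, its longest element $w_0$ has length $l$ and a representative $\bar w$, and $\varrho$ is half the sum of the positive roots. For a positive root $\alpha$, the root subgroups of $\alpha$ and $-\alpha$ are $x_\alpha(t)$ and $y_\alpha(t)$. The Weyl denominator is
$$
J(\la)=\la^{\varrho}\prod_{\alpha>0}(1-\la^{-\alpha}),\qquad\la\in T.
$$
Symbols such as $dg$, $dn$, $d\la$ denote invariant forms of top degree, and $\doteq$ means equality up to a nonzero constant factor.

Take a cell decomposition of $\Sigma_g$ with sets $V,E,F$ of vertices, edges and faces, and central elements $\zeta_f$ $(f\in F)$ with product $\zeta$. A \emph{cocycle} is a point of the fiber over $(\zeta_f)$ of the map $G^E\to G^F$ which multiplies around each face. Then $X$ is the quotient of the set of cocycles by the gauge group $G^V$. On the open set of closed orbits with stabilizer $Z$ we put
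\begin{equation}\label{eq:torsion}
\Omega=\frac{dg^E}{dg^F\,dg^V}.
\end{equation}
Here the first division is the residue along the fiber, and the second is contraction with the gauge action. This form is the Reidemeister torsion of the adjoint local system, so up to sign it is independent of the cell decomposition. By Witten \cite{Wit} it is a constant multiple of the top power of the Atiyah--Bott--Goldman form. Our proofs use only \eqref{eq:torsion}.

\section{The standard cocycle on a pair of pants}

By a \emph{flag} we mean a point of $G/B^-$. Two flags are \emph{opposite} if their stabilizers are opposite Borel subgroups. The flag $\bar wB^-$ has stabilizer $B$. The flags opposite to both $\bar wB^-$ and $B^-$ are the $nB^-$ with $n\in U^*:=U\cap B^-\bar wB^-$. For such $n$ we write
\begin{equation}\label{eq:bruhat}
n=p(n)\,[n]\,\bar w\,u,\qquad p(n),u\in U^-,\quad[n]\in T.
\end{equation}

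Choose simple roots $\alpha_1,\dots,\alpha_l$ such that $s_{\alpha_1}\cdots s_{\alpha_l}$ is a reduced expression of $w_0$. Put $w_k=s_{\alpha_1}\cdots s_{\alpha_k}$ for $k\ge1$, and $\beta_k=s_{\alpha_1}\cdots s_{\alpha_{k-1}}\alpha_k$. The $\beta_k$ are the positive roots. The next lemma is well known; see \cite{Lus,Rie}.

\begin{lem}\label{lem:lusztig}
The map $t\mapsto n=x_{\alpha_1}(t_1)\cdots x_{\alpha_l}(t_l)$ from $(\bC^*)^l$ to $U$ is birational. Up to a constant element of $T$ we have $[n]=\prod_k\beta_k^\vee(t_k)$. With $p=p(n)$ and $d\log t=\bigwedge_k dt_k/t_k$, we have
$$
dp\doteq[n]^{-\varrho}\,d\log t,\qquad dn\doteq[n]^{\varrho}\,d\log t .
$$
\end{lem}

\begin{proof}
In $SL_2$ we have $x_\alpha(t)=y_\alpha(t\inv)\,\alpha^\vee(t)\,\bar s_\alpha\,y_\alpha(t\inv)$. Put $h_k=\prod_{j\le k}\beta_j^\vee(t_j)$ and $\bar w_k=\bar s_{\alpha_1}\cdots\bar s_{\alpha_k}$. We claim that
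$$
x_{\alpha_1}(t_1)\cdots x_{\alpha_k}(t_k)\in y_{\beta_1}(z_1)\cdots y_{\beta_k}(z_k)\,h_k\bar w_k\,U^-,\qquad
z_k=\pm h_{k-1}^{-\beta_k}\,(t_k\inv+\varphi_k),
$$
where $\varphi_k$ depends only on $t_1,\dots,t_{k-1}$. Indeed, let $u\in U^-$ be the last factor at the previous step. Then $u\,y_{\alpha_k}(t_k\inv)=y_{\alpha_k}(t_k\inv+\varphi_k)\,u'$, where $u'$ lies in the product of the other negative root subgroups. That product is normalized by $T$ and $\bar s_{\alpha_k}$, so the claim follows by induction.

The change of variables $t\mapsto z$ is triangular and birational. The map $n\mapsto p(n)$ is birational too, because $U$ and $U^-$ both parametrize open sets of flags. This proves the first two assertions. The exponent of $t_j$ in $dp/d\log t$ is $-1-\sum_{k>j}\langle\beta_k,\beta_j^\vee\rangle$. It equals $-\langle\varrho,\beta_j^\vee\rangle$, since $\sum_{k>j}\beta_k=\varrho+w_j\varrho$ and $\langle w_j\varrho,\beta_j^\vee\rangle=-1$. This gives $dp$.

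Finally $n=p\bar w\,b$ with $b\in B^-$ of $T$-part $w_0[n]$, and $b$ acts on $\fg/\fb^-$ with determinant $[n]^{-2\varrho}$. Hence $dp\doteq[n]^{-2\varrho}dn$, which gives $dn$.
\end{proof}

A \emph{framed cocycle} on a pair of pants consists of $C_1,C_2,C_3\in G$ with $C_1C_2C_3=1$, and a flag $F_j$ fixed by $C_j$ for each $j$. If $F_j$ has stabilizer $kBk\inv$, the \emph{eigenvalue} $\la_j\in T$ is the $T$-part of $k\inv C_jk\in B$.

\begin{prop}\label{prop:std}
A framed cocycle whose flags are pairwise opposite is conjugate to one of the form
\begin{equation}\label{eq:std}
\begin{gathered}
F_1=\bar wB^-,\qquad F_2=B^-,\qquad F_3=nB^-,\\
C_1=n\,\la\,n'^{\,-1},\qquad C_2=p(n')\,\mu\,p(n)\inv,
\end{gathered}
\end{equation}
with $n,n'\in U^*$ and $\la,\mu\in T$. This \emph{standard cocycle} is unique up to conjugation by $T$, and all values of $n,n',\la,\mu$ occur. Its eigenvalues are
\begin{equation}\label{eq:eigen}
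\la_1=\la,\qquad\la_2=w_0\mu,\qquad\la_3\inv=w_0(\la_1\la_2)\,[n]\,[n']\inv .
\end{equation}
\end{prop}

\begin{proof}
Normalizing $F_1$ and $F_2$ leaves only conjugation by $T$. The flag $F'=C_2F_3=C_1\inv F_3$ is opposite to $F_1$ and $F_2$, so $F'=n'B^-$ with $n'\in U^*$. Since $C_1\in B$ sends $n'B^-$ to $nB^-$, we have $n\inv C_1n'\in B\cap B^-=T$. In the same way $p(n')\inv C_2\,p(n)\in T$. Conversely, \eqref{eq:std} implies $C_1C_2F_3=F_3$.

By \eqref{eq:bruhat}, the element $n\inv C_1C_2\,n$ lies in $B^-$ and has $T$-part $\la\cdot w_0(\mu[n][n']\inv)$. The stabilizer of $F_3$ is the conjugate of $B$ by $n\bar w$. This gives \eqref{eq:eigen}.
\end{proof}

We put $\alpha_{l+k}=\alpha_k$ and apply Lemma \ref{lem:lusztig} to $n$ and to $\la n'^{\,-1}\la\inv$. Thus
\begin{equation}\label{eq:C1}
n=x_{\alpha_1}(t_1)\cdots x_{\alpha_l}(t_l),\qquad
C_1=x_{\alpha_1}(t_1)\cdots x_{\alpha_{2l}}(t_{2l})\,\la .
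\end{equation}
The element $n'$ is the product for the reversed word with parameters $-t_{l+k}\la^{-\alpha_k}$, so the lemma applies to $n'$ as well. Conjugation by $s\in T$ multiplies $t_k$ by $s^{\alpha_k}$. We obtain a torus
$$
\bY=\bigl((\bC^*)^{2l}\times T\times T\bigr)/T
$$
of dimension $\dim G$, whose invariant volume form we denote by $\Theta$. Setting one $t_k$ equal to $1$ for each simple root gives a section of the quotient map. So we may regard $\bY$ as a family of standard cocycles.

By \eqref{eq:eigen}, the map $(\la_1,\la_2,\la_3):\bY\to T^3$ is a translate of a homomorphism. This homomorphism is a split surjection, because the $\beta_k^\vee$ include the simple coroots, which form a basis of the cocharacters of $T$. Hence
\begin{equation}\label{eq:split}
\bY\cong T^3\times\bK
\end{equation}
for a torus $\bK$ of dimension $\dim G-3r$, the first factor being given by the eigenvalues.

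If $(C_1,C_2)\in G^2$ is generic, then any two of $C_1,C_2,C_3$ form a generic pair. So each $C_j$ is regular semisimple, and in all $|W|^3$ framings the flags are pairwise opposite. Consequently $\bY$ is birationally a Galois cover of $G^2\git G$ with group $W^3$. The $j$-th factor changes $F_j$ and acts on $\la_j$ in the usual way. Cyclic relabeling of the boundary also acts birationally on $\bY$.

\begin{lem}\label{lem:weyl}
Let $\alpha$ be a simple root. Put
$$
z=\la^\alpha,\qquad\sigma_k=\sum_{j\le k,\ \alpha_j=\alpha}t_j,\qquad\sigma=\sigma_{2l},\qquad d_k=\frac{\sigma-\sigma_k+z\sigma_k}{\sigma}.
$$
The reflection $s_\alpha$ in the first factor of $W^3$ fixes $\mu$, sends $\la$ to $s_\alpha\la$, and sends $t_k$ to
$$
t_k'=\begin{cases}t_k/(d_{k-1}d_k),&\text{if }\alpha_k=\alpha,\\[2pt]
t_k\,d_k^{-\langle\alpha_k,\alpha^\vee\rangle},&\text{otherwise.}\end{cases}
$$
\end{lem}

\begin{proof}
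Put $a=(z-1)/\sigma$, so that $d_k=1+a\sigma_k$ and $d_{2l}=z$. The subgroup $y_\alpha$ commutes with $x_\beta$ for every simple root $\beta\ne\alpha$, and
$$
y_\alpha(c)\,x_\alpha(t)=x_\alpha\Bigl(\frac t{1+ct}\Bigr)\,\alpha^\vee(1+ct)\inv\,y_\alpha\Bigl(\frac c{1+ct}\Bigr).
$$
Induction on $k$ gives
$$
y_\alpha(a)\,x_{\alpha_1}(t_1)\cdots x_{\alpha_k}(t_k)=x_{\alpha_1}(t_1')\cdots x_{\alpha_k}(t_k')\,\alpha^\vee(d_k)\inv\,y_\alpha(a/d_k).
$$
Take $k=2l$, and use $y_\alpha(a/z)\la=\la\,y_\alpha(a)$ and $\alpha^\vee(z)\inv\la=s_\alpha\la$. We get
$$
y_\alpha(a)\,C_1\,y_\alpha(a)\inv=x_{\alpha_1}(t_1')\cdots x_{\alpha_{2l}}(t_{2l}')\;s_\alpha\la .
$$
So $y_\alpha(a)\inv F_1$ is the new framing of $C_1$, and conjugation by $y_\alpha(a)$ restores the standard form. This conjugation preserves $F_2$ and $\mu$. By the case $k=l$, it sends $F_3$ to $x_{\alpha_1}(t_1')\cdots x_{\alpha_l}(t_l')B^-$.
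\end{proof}

\section{The Fenchel--Nielsen coordinates}

We use a pants decomposition whose dual graph is a cycle of length $2g-2$ with every second edge doubled. Each $\delta_i$ is then non-separating and bounds two distinct pairs of pants.

Take the following cell decomposition. Each pair of pants has one vertex, three boundary loops, and one face with relation $C_1C_2C_3=1$. Each $\delta_i$ has an edge $g_i$ crossing it and a square with relation
\begin{equation}\label{eq:square}
g_i\,C_i^-\,g_i\inv\,C_i^+=\zeta_i .
\end{equation}
Here $C_i^\pm$ are the loops on the two sides of $\delta_i$, and $\zeta_1=\zeta$, $\zeta_i=1$ for $i>1$. A \emph{framing} of a cocycle is a choice of flags $F_i^\pm$ fixed by $C_i^\pm$ with $g_iF_i^-=F_i^+$. The eigenvalues then satisfy $\la_i^+\la_i^-=\zeta_i$.

Let $\bB\subset\bY^{2g-2}$ be defined by these last equations. By \eqref{eq:split},
$$
\bB\cong T^{3g-3}\times\bK^{2g-2},
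$$
where the first factor records the \emph{lengths} $\la_i^+$. Each projection $\bB\to\bY$ is a translate of a split surjection, because no pair of pants is glued to itself.

A regular semisimple element of $B$ is conjugate to its $T$-part by a unique element of $U$. Hence there are rational maps $k_j:\bY\dashrightarrow G$ with $C_j=k_j\la_jk_j\inv$ and $F_j=k_j\bar wB^-$. Over a generic point of $\bB$, the solutions of \eqref{eq:square} compatible with the framing are
\begin{equation}\label{eq:twist}
g_i=k_i^+\,\tau_i\,(k_i^-)\inv,\qquad\tau_i\in T .
\end{equation}
We call the $\tau_i$ the \emph{twists}. A generic standard cocycle has stabilizer $Z$. So the remaining gauge group is $Z^{2g-2}$, and the twists are well defined in the quotient torus $\bT$ of $T^{3g-3}$ by its image. Put $\bW=W^{3g-3}$.

\begin{prop}\label{prop:FN}
The rational map $\bB\times\bT\dashrightarrow X$ is birationally a Galois cover with group $\bW$. An element $w\in\bW$ acts by
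\begin{equation}\label{eq:Waction}
(y,\tau)\longmapsto\bigl(wy,\ c_w(y)\cdot w(\tau)\bigr)
\end{equation}
for some rational map $c_w:\bB\dashrightarrow\bT$. On $\bB$, the $i$-th factor of $\bW$ acts as in \S1 on the two pairs of pants adjacent to $\delta_i$.
\end{prop}

\begin{proof}
Generic points of $\bB\times\bT$ give pairwise inequivalent framed cocycles. Their restrictions to each pair of pants are generic, so their gauge orbits are closed and have stabilizer $Z$. The dimension of $\bB\times\bT$ is $(2g-2)\dim G$. Since $X$ is irreducible of this dimension (Proposition \ref{prop:sing}), the map is dominant.

By \S1, every other framing of such a cocycle again comes from $\bB\times\bT$. The group $\bW$ permutes the framings simply transitively, which proves the first assertion. Multiplying $\tau_i$ by an element of $T$ multiplies $g_i$ by an element of the centralizer of $C_i^+$, and the framing identifies this centralizer with $T$. Changing the framing by $w$ changes the identification by $w$. This gives \eqref{eq:Waction}.
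\end{proof}

Now let $G$ be any connected reductive group. Write $G=(G^{sc}\times Z_0)/A$, with $G^{sc}$ semisimple and simply connected, $Z_0$ a torus, and $A$ finite and central. Lifting the generators, we find
\begin{equation}\label{eq:general}
X=(X^{sc}\times Z_0^{2g})/A^{2g},
\end{equation}
where $X^{sc}$ is the character variety of $G^{sc}$ for some lift of $\zeta$. The form $\Omega$ on $X$ is the one whose pullback is the product of $\Omega$ on $X^{sc}$ with the invariant form of $Z_0^{2g}$. The group $A^{2g}$ multiplies the values of a cocycle by central elements. So it fixes the $t_k$, acts by translations on $\bB$ and on $Z_0^{2g}$, and commutes with twisting. We put
$$
\bA=\bB\times\bT\times Z_0^{2g},\qquad H=\bW\times A^{2g}.
$$
Then $\bA$ is a torus of dimension $N$, the finite group $H$ acts on it birationally, and
\begin{equation}\label{eq:field}
\bC(X)=\bC(\bA)^H .
\end{equation}

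\section{The first variation of the standard cocycle}

Let $\nu=dC_1\,dC_2/dg$ be the volume form on $G^2\git G$. We denote its pullback to $\bY$ by the same letter.

\begin{thm}\label{thm:pants}
$\nu\doteq J(\la_1)\,J(\la_2)\,J(\la_3)\,\Theta$.
\end{thm}

\begin{proof}
All products below run over the positive roots, and tangent spaces of groups are trivialized on the right. Write $C_1=a\la$ and $C_2=a^-\mu$ with $a\in U$ and $a^-\in U^-$.

First consider the conjugation map $G\times^T(B\times B^-)\to G\times G$. Its differential sends $\xi\in\fu^-\oplus\fu$ to $((1-\Ad C_1)\xi,(1-\Ad C_2)\xi)$. Modulo $\fb\oplus\fb^-$, this map has determinant $\pm\prod(1-\la^{-\alpha})(1-\mu^\alpha)$. Since $\mu=w_0\la_2$, we get
\begin{equation}\label{eq:step1}
\nu\doteq\prod(1-\la_1^{-\alpha})(1-\la_2^{-\alpha})\cdot\frac{da\,da^-\,d\la\,d\mu}{ds},
\end{equation}
where $ds$ is the invariant form on the group $T$ of remaining conjugations.

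Next fix $\la$ and $\mu$, and vary the flags $F=nB^-$ and $F'=n'B^-$. Let $\dot a\in\fu$ and $\dot a^-\in\fu^-$ be the variations of $a$ and $a^-$, viewed as vector fields on the flag variety. Differentiating $C_1F'=F$ and $C_2F=F'$ gives
$$
\dot a(F)=\dot F-C_{1*}\dot F',\qquad\dot a^-(F')=\dot F'-C_{2*}\dot F .
$$
Evaluation at $F$ identifies $da$ with $dn$. Evaluation at $F'$ identifies $da^-$ with $dp'$, where $p'=p(n')$. The block determinant of this linear system is $\det(1-(C_1C_2)_*)$ on the tangent space at $F$. There $C_1C_2=C_3\inv$ has the eigenvalues $\la_3^\alpha$, $\alpha>0$. Therefore
\begin{equation}\label{eq:step2}
da\,da^-\doteq\prod(1-\la_3^\alpha)\;dn\,dp' .
\end{equation}

By Lemma \ref{lem:lusztig}, we have $dn\,dp'\,d\la\,d\mu/ds\doteq[n]^\varrho[n']^{-\varrho}\,\Theta$. Combining this with \eqref{eq:step1} and \eqref{eq:step2}, we obtain
$$
\nu\doteq J(\la_1)J(\la_2)J(\la_3)\cdot\la_1^{-\varrho}\la_2^{-\varrho}\la_3^{\varrho}\,[n]^\varrho[n']^{-\varrho}\cdot\Theta .
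$$
The middle factor is $1$ by \eqref{eq:eigen}, because $w_0\varrho=-\varrho$.
\end{proof}

The following is the analogue of Wolpert's formula. For $G=SL_2$ the torus $\bK$ is a point, and the statement is the top exterior power of the complexification of \eqref{eq:W}.

\begin{thm}\label{thm:wolpert}
For every connected reductive $G$, the pullback of $\Omega$ to $\bA$ is a nonzero invariant form. For $G$ semisimple and simply connected, this reads
$$
\Omega\doteq\bigwedge_{i=1}^{3g-3}(d\tau_i\wedge d\la_i^+)\wedge\bigwedge_Pd\kappa_P,
$$
where $d\tau_i$ and $d\la_i^+$ are invariant volume forms on $T$, and $d\kappa_P$ is an invariant volume form on the torus $\bK$ of the pair of pants $P$.
\end{thm}

\begin{proof}
By \eqref{eq:general} it suffices to treat the simply connected case. Let $r_i$ be the left-hand side of \eqref{eq:square}. For our cell decomposition, \eqref{eq:torsion} becomes
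$$
\Omega\doteq\prod_P\nu_P\cdot\prod_i\frac{dg_i}{dr_i}.
$$
Substitute $g_i=k_i^+\exp(\xi)\,\tau_i\,(k_i^-)\inv$ with $\xi\in\fu\oplus\fu^-$. Then $r_i$ is conjugate to $\exp(\xi)\,\la_i^-\exp(-\xi)\,\la_i^+$. At a solution, its differential is $(1-\Ad\la_i^-)\xi$ on $\fu\oplus\fu^-$, plus the logarithmic differential of $\la_i^+\la_i^-$. Hence
$$
\frac{dg_i}{dr_i}\doteq\frac{d\tau_i}{J(\la_i^-)^2\;d(\la_i^+\la_i^-)} .
$$
By Theorem \ref{thm:pants}, the two adjacent pairs of pants contribute $J(\la_i^+)J(\la_i^-)$. On $\bB$ this is a constant multiple of $J(\la_i^-)^2$, so all Weyl denominators cancel. What remains is $\prod_P\Theta_P/\prod_id(\la_i^+\la_i^-)$, an invariant form on $\bB$, times $\prod_id\tau_i$.
\end{proof}

\section{The skeleton}

Let $\eta\ne0$ be a rational form of top degree on a variety with function field $K$. A \emph{divisor} of $K$ is a prime divisor on some normal model. We call $\eta$ \emph{logarithmic} if $\ord_E\eta\ge-1$ for every divisor $E$, and we call $E$ \emph{polar} if equality holds. If $K'/K$ is finite and $E'$ lies over $E$ with ramification index $e$, then
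\begin{equation}\label{eq:ram}
\ord_{E'}\eta+1=e\,(\ord_E\eta+1).
\end{equation}
So Theorem \ref{thm:wolpert} shows that \emph{$\Omega$ is logarithmic}.

For logarithmic $\eta$, the \emph{skeleton} $\Sk(\eta)$ is the closure of the set of valuations $t\ord_E$ with $t\ge0$ and $E$ polar. The closure is taken among the real valuations of $K$ trivial on $\bC$, for pointwise convergence. The \emph{link} is the quotient of $\Sk(\eta)\setminus\{0\}$ by scaling. We use the following standard description \cite{MN,MMS}.

\medskip
\noindent$(*)$ \emph{If $(M,D_M)$ is a projective dlt pair with $D_M$ reduced and $\dv\eta=-D_M$, then $\Sk(\eta)$ is the cone of monomial valuations at the strata of $D_M$. Its link is homeomorphic to the dual complex of $D_M$.}

\medskip
In particular, the skeleton of the invariant form on a torus $\mathbb S$ is the real cocharacter space, which we denote by $\Sk(\mathbb S)$. A vector $v$ acts as the valuation $\sum c_\chi\chi\mapsto\min\{\langle\chi,v\rangle;\ c_\chi\ne0\}$. A birational automorphism which preserves the invariant form up to a constant acts on $\Sk(\mathbb S)$ by a homeomorphism commuting with scaling. We write $\fa=\Sk(T)$, where $T$ is the maximal torus of $G^{sc}$.

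By Theorem \ref{thm:pants}, the group $W^3$ and the cyclic relabeling preserve $\Theta$ up to constants. So they act on $\Sk(\bY)$.

\begin{lem}\label{lem:wall}
Let $v\in\Sk(\bY)$, and let $\alpha$ be a simple root with $v(\la_j^\alpha)=0$. Then the reflection $s_\alpha$ in the $j$-th factor of $W^3$ fixes $v$.
\end{lem}

\begin{proof}
By cyclic symmetry we may assume $j=1$. Use the notation of Lemma \ref{lem:weyl}, and divide the numerator and denominator of $d_k$ by some $t_{k_0}$ with $\alpha_{k_0}=\alpha$. Both become sums of characters of $\bY$ with positive coefficients, and the two sums differ only by factors of $z$ in some terms. Since $v(z)=0$, we get $v(d_k)=0$.

By Lemma \ref{lem:weyl}, $s_\alpha$ multiplies each character of $\bY$ by a monomial in $z$ and the $d_k$. So $v$ and $s_\alpha v$ agree on characters. Both lie in $\Sk(\bY)$, hence they are equal.
\end{proof}

\begin{thm}\label{thm:skeleton}
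There is a homeomorphism
$$
\Sk(\bA)/H\;\cong\;\bigl((\fa\oplus\fa)/W\bigr)^{3g-3}\times\bR^m
$$
commuting with scaling, where $W$ acts diagonally and $m=N-(6g-6)\dim\fa$. The quotient of $(\Sk(\bA)/H)\setminus\{0\}$ by scaling is homeomorphic to $S^{N-1}$.
\end{thm}

\begin{proof}
The group $H$ preserves the pullback of $\Omega$, so it acts on $\Sk(\bA)$. It preserves the subfield $\bC(\bB)$, so it also acts on the quotient $\Sk(\bB)=\fa^{3g-3}\times I$, where $I=\Sk(\bK)^{2g-2}$.

We first consider $A^{2g}$. Translations of a torus fix every monomial valuation, so $A^{2g}$ acts trivially on $\Sk(\bB)$ and $\Sk(Z_0^{2g})$. It commutes with twisting, so it acts by translations on each fiber $\Sk(\bT)$. A translation of finite order of a real vector space is trivial. Hence $A^{2g}$ acts trivially on $\Sk(\bA)$.

Next we linearize the action of $\bW$ on $\Sk(\bB)$. The projection $\ell:\Sk(\bB)\to\fa^{3g-3}$ is equivariant for the usual action on the target. Suppose that $\ell(y)$ is dominant. Its stabilizer is generated by the simple reflections which fix it. A point of $\Sk(\bB)$ is determined by its images in the $2g-2$ copies of $\Sk(\bY)$. So each of these reflections fixes $y$, by Lemma \ref{lem:wall}.

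It follows that every $\bW$-orbit in $\Sk(\bB)$ contains exactly one point over the dominant chamber. Let $\kappa(y)\in I$ be the $I$-coordinate of that point in the orbit of $y$. The map $\kappa$ is invariant and commutes with scaling. It is continuous over each closed chamber, hence continuous. The map
$$
(\ell,\kappa):\Sk(\bB)\to\fa^{3g-3}\times I
$$
is a homeomorphism, with inverse $(w\ell_0,k)\mapsto w\cdot(\ell_0,k)$ for dominant $\ell_0$. In these coordinates $\bW$ acts trivially on $I$.

Finally we treat the twists. We have $\Sk(\bT)=\fa^{3g-3}$. By \eqref{eq:Waction}, an element $w$ acts on $\Sk(\bB)\times\Sk(\bT)$ by
$$
(y,\theta)\longmapsto\bigl(wy,\ \hat c_w(y)+w\theta\bigr),
$$
where $\hat c_w(y)$ is obtained by applying the valuation $y$ to the components of $c_w$. So $\bW$ maps fibers to fibers affinely. Let $b(y)$ be the barycenter of the $|\bW|$ points $w\inv(wy,0)$ in the fiber over $y$. Then $b$ is a continuous equivariant section which commutes with scaling, and $\theta-b(y)$ transforms linearly.

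In the coordinates $\ell$, $\theta-b$, $\kappa$, together with those of $\Sk(Z_0^{2g})$, the $i$-th factor of $\bW$ acts diagonally on the $i$-th copy of $\fa\oplus\fa$ and trivially on everything else. This proves the first assertion.

Identify $\fa\oplus\fa$ with $\fa\otimes\bC$. By Chevalley's theorem, a system of basic invariants gives a homeomorphism of $(\fa\otimes\bC)/W$ with $\bC^{\dim\fa}$. Thus $\Sk(\bA)/H\cong\bR^N$, and scaling acts diagonally with positive weights. Each nonzero orbit meets the unit sphere exactly once, which proves the second assertion.
\end{proof}

\section{The compactification}

Theorem \ref{thm:wolpert} is a birational statement, so it does not by itself bound the log Kodaira dimension of $X$. For that we use the mapping class group.

\begin{lem}\label{lem:const}
Let $f$ be a regular function on $X$ with $\ord_Ef\ge0$ for every polar divisor $E$ of $\Omega$. Then $f$ is constant.
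\end{lem}

\begin{proof}
By \eqref{eq:ram}, the hypothesis is unchanged by pulling back to a finite cover. So $v(f)\ge0$ for all $v\in\Sk(\bA)$. The cocycle depends regularly on the twists \eqref{eq:twist} and on $Z_0^{2g}$. Hence $f=\sum f_\chi\chi$, a finite sum over characters $\chi$ of $\bT\times Z_0^{2g}$ with $f_\chi\in\bC(\bB)$. For $v$ trivial on $\bC(\bB)$, we get $\langle\chi,v\rangle\ge0$ whenever $f_\chi\ne0$. As this holds for both $v$ and $-v$, only the trivial character occurs. Thus $f$ is independent of the twists and of $Z_0^{2g}$.

We may therefore assume that $G$ is semisimple. The elementary symmetric functions of the translates of $f$ under $Z^{2g}$ satisfy the same hypothesis, and it suffices to show that they are constant. So we may assume that $G$ is adjoint.

The mapping class group then acts on $X$ and preserves $\Omega$ up to sign. Hence it preserves the set $\mathcal V$ of all functions satisfying the hypothesis. The Dehn twist along $\delta_1$ changes only $\tau_1$, so it fixes $\mathcal V$ pointwise. Since $\delta_1$ is non-separating, the conjugates of this twist generate the mapping class group. Therefore $f$ is invariant.

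Let $K\subset G$ be a maximal compact subgroup. By Pickrell and Xia \cite[Theorem 0.1]{PX}, the mapping class group acts ergodically on each component of the $K$-character variety, for the Lebesgue measure class. So $f$ is constant on the non-singular part of the component that maps to $X$. The image of this part contains a totally real submanifold of $X$ of real dimension $N$, so it is Zariski dense. Hence $f$ is constant.
\end{proof}

We use the following results of Birkar, Cascini, Hacon and McKernan \cite{BCHM}. Let $(M,\Delta)$ be a $\bQ$-factorial projective klt pair with $\Delta$ big. Then the minimal model program with scaling terminates, both absolutely and over a projective base. If $K_M+\Delta$ is nef, it is semiample. If $K_M+\Delta\sim_\bQ0$, the section ring of every divisor on $M$ is finitely generated.

\begin{proof}[Proof of the Main Theorem, part {\rm(1)}]
Choose a normal projective $X_0\supset X$ whose boundary is the support of an effective ample Cartier divisor. Let $M_0\to X_0$ be a log resolution which is an isomorphism over the smooth locus of $X$. Let $L$ be the pullback of the ample divisor, and $D_0$ its support. Put
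$$
E_0=\dv\Omega+D_0\sim K_{M_0}+D_0 .
$$
This divisor is effective. Along $D_0$ this holds because $\Omega$ is logarithmic. Elsewhere it holds because $X$ has canonical singularities and $\Omega$ generates its canonical sheaf (Proposition \ref{prop:sing}).

A section of $k(K_{M_0}+D_0)$ has the form $f\,\Omega^{\otimes k}$ with $f$ regular on $X$. Since $(M_0,D_0)$ is log canonical, the section has a pole of order at most $k$ along every divisor of $\bC(X)$. So $f$ is constant by Lemma \ref{lem:const}. Thus $K_{M_0}+D_0$ has Iitaka dimension zero.

The divisor $L$ is big and semiample, with support $D_0$. For a general $L'\sim_\bQ L$ and small rational $\varepsilon>0$, the boundary $\Delta=D_0-\varepsilon L+\varepsilon L'$ is klt and big, and $\Delta\sim_\bQ D_0$. So we can run the minimal model program for $K_{M_0}+D_0$, and it preserves the dlt property.

We first run it over $X_0$, and obtain a pair $(M_1,D_1)$. The open set $M_1^\circ=M_1\setminus D_1$ is the preimage of $X$. On it, the image $E_1$ of $E_0$ is effective, exceptional and nef over $X$, so it vanishes by the negativity lemma. Hence $E_1$ is supported on $D_1$. If $X$ is smooth, then $E_0$ is already supported on $D_0$, and $M_1^\circ=X$.

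We then run the absolute program, and obtain a $\bQ$-factorial dlt pair $(M,D_M)$ with $K_M+D_M$ semiample. Its Iitaka dimension is zero, so $K_M+D_M\sim_\bQ0$. The image of $E_1$ is effective and $\bQ$-linearly trivial, hence zero. This says that $\dv\Omega=-D_M$.

Each contracted curve has negative intersection with the image of $E_1$, so it lies in the boundary. Therefore $M_1^\circ$ is an open subset of $M\setminus D_M$, and its complement has codimension at least two. Since $X$ is affine and $M$ is normal, the morphism $M_1^\circ\to X$ extends to $M\setminus D_M$. But $M_1^\circ$ is proper over $X$, so it is also closed in $M\setminus D_M$. Hence $M\setminus D_M=M_1^\circ$.

It remains to construct $\overline X$. The image $L_M$ of $L$ is big and has support $D_M$. The image of $\Delta$ is a big klt boundary with $K_M+\Delta\sim_\bQ0$, so the section ring of $L_M$ is finitely generated. Let $\overline X$ be its $\operatorname{Proj}$. The tautological section defines an ample divisor on $\overline X$, whose complement is the spectrum of $\mathcal O(M\setminus D_M)=\mathcal O(X)$. The map $M\dashrightarrow\overline X$ is a birational contraction, so $\dv\Omega=-D$ on $\overline X$. The log discrepancy of a divisor $E$ for $(\overline X,D)$ is then $\ord_E\Omega+1\ge0$. So the pair is log canonical.
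\end{proof}

\begin{proof}[Proof of parts {\rm(2)} and {\rm(3)}]
By \eqref{eq:field} and \eqref{eq:ram}, restriction of valuations gives a continuous map $\Sk(\bA)\to\Sk(\Omega)$. It commutes with scaling, and its image contains all multiples of polar divisors. Its fibers are the $H$-orbits, since the Galois group permutes the extensions of a valuation transitively.

Both links are compact Hausdorff spaces, by $(*)$ and part (1). So the induced map of links, which has dense image, is surjective. It identifies the link of $\Sk(\Omega)$ with the quotient of the link of $\Sk(\bA)$ by $H$. By Theorem \ref{thm:skeleton} this quotient is $S^{N-1}$. By $(*)$ it is the dual complex of $D_M$. This proves (2).

Now let $X$ be smooth. Take a log resolution of $(M,D_M)$ which is an isomorphism over $X=M\setminus D_M$. It is a simple normal crossing compactification of $X$. By de Fernex, Koll\'ar and Xu \cite{dFKX}, the dual complex of the reduced boundary of a dlt pair is homotopy equivalent to the dual complex of its full preimage in a log resolution. The homotopy type of the latter is the same for all simple normal crossing compactifications of $X$; see \cite{Pay}. This proves (3).
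\end{proof}

\section{Appendix: The singularities of the character variety}

We rely on two results for a connected semisimple group $G$ and $g\ge2$. Li \cite{Li} proved that the obstruction class gives a bijection from the connected components of $\Hom(\pi_1\Sigma_g,G)$ to $\pi_1(G)$. Herbig, Schwarz and Seaton \cite{HSS} proved that $\Hom(\pi_1\Sigma_g,G)$ is a complete intersection, of dimension $(2g-1)\dim G$, with rational singularities.

\begin{prop}\label{prop:sing}
The variety $X$ is irreducible and normal, has canonical singularities, and $\Omega$ generates its canonical sheaf. If $G$ is semisimple, then $N=(2g-2)\dim G$.
\end{prop}

\begin{proof}
Suppose first that $G$ is semisimple and simply connected. Let $R\subset G^{2g}$ be the set of solutions of $\prod[a_i,b_i]=\zeta$. It is an \'etale Galois cover, with group $Z^{2g}$, of one connected component of $\Hom(\pi_1\Sigma_g,G/Z)$. So $R$ is normal and has rational singularities. The abelian group $Z^{2g}$ permutes its components transitively, so they all have the same stabilizer.

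Every element of $G$ is a commutator. Hence, for each $i$, the set $R$ contains a copy of $T\times T$ on which $(a_i,b_i)$ varies freely and the other generators are fixed. So the $i$-th factor $Z^2$ of $Z^{2g}$ preserves a component. It follows that $R$ is irreducible. The quotient $X=R\git G$ is irreducible and normal, and it has rational singularities by Boutot's theorem \cite{Bou}.

Over the set $X^\circ$ of closed orbits with stabilizer $Z$, the map $R\to X$ is a principal $G/Z$-bundle and the product of commutators is a submersion. So $X^\circ$ is smooth of dimension $(2g-2)\dim G$, and $\Omega$ has neither zeros nor poles on it.

Any other closed orbit comes from the centralizer $G'$ of a non-central semisimple element. Up to conjugacy there are finitely many such $G'$. Each is a proper connected reductive subgroup containing a maximal torus. Let $c$ be the dimension of the center of $G'$, and $d=\dim G-\dim G'$. Counting roots gives $d\ge\max(2,2c)$. By \eqref{eq:general} and induction on the dimension of the group, the character varieties of $G'$ have dimension $(2g-2)\dim G'+2c$. So their images in $X$ have codimension at least $(2g-2)d-2c\ge d\ge2$. Hence $\Omega$ generates the canonical sheaf. Rational singularities with invertible canonical sheaf are canonical.

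For general $G$ we use \eqref{eq:general}. The finite group $A^{2g}$ preserves the nowhere vanishing volume form of $X^{sc}\times Z_0^{2g}$. So no element acting nontrivially fixes a divisor pointwise, and the form descends to a generator of the canonical sheaf of $X$. A finite quotient of a variety with rational singularities has rational singularities, and we conclude as before.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[AB]{AB} H. Arg\"uz and P. Bousseau, Log Calabi--Yau compactifications of $SL(2,\bC)$ character varieties, preprint.

\bibitem[AFF]{AFF} A. Ayilliath-Kutteri, M. Farajzadeh-Tehrani and C. Frohman, The geometric P$=$W conjecture and Thurston's compactification, preprint.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).

\bibitem[BK]{BK} A. Berenstein and D. Kazhdan, Geometric and unipotent crystals, Geom. Funct. Anal., Special Volume (2000).

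\bibitem[Bou]{Bou} J.-F. Boutot, Singularit\'es rationnelles et quotients par les groupes r\'eductifs, Invent. Math. 88 (1987).

\bibitem[dFKX]{dFKX} T. de Fernex, J. Koll\'ar and C. Xu, The dual complex of singularities, Adv. Stud. Pure Math. 74 (2017).

\bibitem[FG]{FG} V. Fock and A. Goncharov, Moduli spaces of local systems and higher Teichm\"uller theory, Publ. Math. IH\'ES 103 (2006).

\bibitem[G]{G1} W. Goldman, The symplectic nature of fundamental groups of surfaces, Adv. Math. 54 (1984).

\bibitem[GS]{GS} A. Goncharov and L. Shen, Donaldson--Thomas transformations of moduli spaces of $G$-local systems, Adv. Math. 327 (2018).

\bibitem[HK]{HK} L. Hollands and O. Kidwai, Higher length-twist coordinates, generalized Heun's opers, and twisted superpotentials, Adv. Theor. Math. Phys. 22 (2018).

\bibitem[HSS]{HSS} H.-C. Herbig, G. Schwarz and C. Seaton, When does the zero fiber of the moment map have rational singularities?, Geom. Topol. 28 (2024).

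\bibitem[Kaw]{Kaw} N. Kawazumi, A topological proof of Wolpert's formula for the Weil--Petersson symplectic form in terms of the Fenchel--Nielsen coordinates, arXiv preprint (2024).

\bibitem[KNPS]{KNPS} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, Harmonic maps to buildings and singular perturbation theory, Comm. Math. Phys. 336 (2015).

\bibitem[Li]{Li} J. Li, The space of surface group representations, Manuscripta Math. 78 (1993).

\bibitem[Lus]{Lus} G. Lusztig, Total positivity in reductive groups, in: Lie theory and geometry, Progr. Math. 123 (1994).

\bibitem[MMS]{MMS} M. Mauri, E. Mazzon and M. Stevenson, On the geometric P$=$W conjecture, Selecta Math. 28 (2022).

\bibitem[MN]{MN} M. Musta\c t\u a and J. Nicaise, Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton, Algebr. Geom. 2 (2015).

\bibitem[Pay]{Pay} S. Payne, Boundary complexes and weight filtrations, Michigan Math. J. 62 (2013).

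\bibitem[PX]{PX} D. Pickrell and E. Xia, Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces, Comment. Math. Helv. 77 (2002).

\bibitem[Rie]{Rie} K. Rietsch, A mirror symmetric construction of $qH^*_T(G/P)_{(q)}$, Adv. Math. 217 (2008).

\bibitem[Si]{Si} C. Simpson, The dual boundary complex of the $SL_2$ character variety of a punctured sphere, Ann. Fac. Sci. Toulouse Math. 25 (2016).

\bibitem[Su]{Su} T. Su, Cell decomposition and dual boundary complexes of character varieties, arXiv preprint (2023).

\bibitem[SWZ]{SWZ} Z. Sun, A. Wienhard and T. Zhang, Flows on the $PGL(V)$-Hitchin component, Geom. Funct. Anal. 30 (2020).

\bibitem[SZ]{SZ} Z. Sun and T. Zhang, The Goldman symplectic form on the $PGL(V)$-Hitchin component, arXiv:1709.03589.

\bibitem[W]{W} S. Wolpert, On the Weil--Petersson geometry of the moduli space of curves, Amer. J. Math. 107 (1985).

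\bibitem[Wh]{Wh} J. P. Whang, Global geometry on moduli of local systems for surfaces with boundary, Compos. Math. 156 (2020).

\bibitem[Wit]{Wit} E. Witten, On quantum gauge theories in two dimensions, Comm. Math. Phys. 141 (1991).

\end{thebibliography}

\end{document}
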